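# The spectrum of the Dirichlet p-Laplacian need not be discrete

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p\ne2$ and every $n\ge2$ we construct a bounded domain in $\mathbb R^n$ on which the Dirichlet $p$-Laplacian has infinitely many eigenvalues in a bounded interval. For $p>2$ and $n=2$, the eigenvalues can accumulate at the second eigenvalue.

## 1. Introduction

Let $1<p<\infty$, and let $\Omega\subset\mathbb R^n$ be a bounded domain (a connected open set). Its spectrum is the set of $\lambda$ for which
$$-\operatorname{div}(|\nabla u|^{p-2}\nabla u)=\lambda|u|^{p-2}u$$
has a nonzero solution in $W^{1,p}_0(\Omega)$. If $p=2$ or $n=1$, the spectrum is a sequence tending to infinity. Whether this holds in general is a long-standing question.

**Previous results.** The spectrum is closed, and $\lambda_1$ is simple and isolated [An, Lin]. The spectrum contains the Ljusternik–Schnirelmann (LS) sequence $\lambda_k\to\infty$ [GP] and misses $(\lambda_1,\lambda_2)$ [AT]. The eigenvalue $\lambda_2$ is a mountain pass value [CFG], even on quasi open sets, as shown by Fusco, Mukherjee and Zhang [FMZ].

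Binding and Rynne [BR] found non-LS eigenvalues for periodic and Neumann problems with weights or potentials. Brasco and Franzina [BF] found a non-discrete spectrum for a different problem, with right-hand side $|u|^{q-2}u$, $q<p$, on disconnected sets.

For the problem above, the strongest result is due to Bobkov [Bo]: a non-LS eigenvalue exists on certain rectangles when $p>2$ is close to $2$. He records discreteness as open. Whether $\lambda_2$ is isolated is listed as open in [FPS].

**New results.**

**Theorem A.** *Let $n\ge2$ and $p\in(1,\infty)\setminus\{2\}$. There is a bounded domain in $\mathbb R^n$ whose spectrum has a finite accumulation point.*

**Theorem B.** *Let $p>2$. There is a bounded planar domain with a sequence of eigenvalues decreasing strictly to $\lambda_2$.*

**Theorem C.** *For $n,p$ as in Theorem A and every $N$, some bounded $C^\infty$ domain in $\mathbb R^n$ has at least $N$ non-LS eigenvalues.*

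By Theorem A, no minimax scheme producing a sequence that tends to infinity can describe the spectrum of every domain. The domains in Theorems A and B are obtained as limits, and no boundary regularity is claimed for them. We do not decide whether the spectrum is always countable.

**The idea.** Removing part of the nodal line of an eigenfunction $u$ from the domain leaves $u$ an eigenfunction. The nonlinear problem sees the removed set through its $p$-capacity, while the second variation at $u$ sees it through its $2$-capacity. For $p\ne2$, an arbitrarily small perturbation of the domain can therefore change the Morse index of $u$, which creates nearby eigenvalues. The main work is to show that this can be repeated indefinitely.

## 2. Setting

Let $U=(-1,1)^2$ and $\omega=(1+\varepsilon x_1)^{n-2}$, where a small $\varepsilon>0$ is fixed in Section 6. From now on domains lie in $U$, and integrals and norms use the weight $\omega$. Put
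$$X(\Omega)=W^{1,p}_0(\Omega),\qquad R(z)=\frac{\int|\nabla z|^p}{\int|z|^p},\qquad F_\lambda(z)=\int|\nabla z|^p-\lambda\int|z|^p .$$
Eigenfunctions are critical points of $R$, normalized by $\|u\|_p=1$.

For $n=2$ put $\Omega^\sharp=\Omega$. For $n\ge3$ put
$$\Omega^\sharp=\{(y,x_2)\in\mathbb R^{n-1}\times\mathbb R:\ (|y|-1/\varepsilon,\,x_2)\in\Omega\}.$$
Averaging test functions over rotations shows that every eigenvalue of $\Omega$ belongs to the spectrum of the domain $\Omega^\sharp$.

We use the following known facts.

* On a domain, $\lambda_1$ is simple and all other eigenfunctions change sign.
* Eigenfunctions are bounded. They are $C^{1,\alpha}$ in the interior and up to each side of a $C^2$ slit, with uniform estimates [Lie], and $C^{2,\alpha}$ where $\nabla u\neq0$. The set $\{\nabla u=0,\ u\ne0\}$ is null [Lou].
* If $p>2$, planar functions with bounded $p$-Laplacian are locally $C^{1,1/(p-1)}$ [ATU].
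* Suppose $u\not\equiv0$ solves $-\Delta_pu=f(x,u,\nabla u)$ in a planar domain, with $|f(x,s,\xi)|\le C(|s|^{p-1}+|\xi|^{p-1})$. Then each point where $u=|\nabla u|=0$ is an isolated critical point of negative index [Me, Theorem I].

### Convergence of domains

We write $\Omega_k\to\Omega$ for Mosco convergence: each element of $X(\Omega)$ is a strong limit of elements of $X(\Omega_k)$, and all subsequential weak limits of such elements lie in $X(\Omega)$. This convergence comes from a pseudometric. Increasing sequences converge to their union. For $p>2$ it is equivalent to Hausdorff convergence of the complements in $\overline U$.

Let $Tz$ be the normalized minimizer on $X(\Omega)$ of $y\mapsto\int|\nabla y|^p-p\int|z|^{p-2}zy$. This inverse iteration preserves nonnegativity, is odd, and is continuous in $(\Omega,z)$ from $L^p$ to $W^{1,p}$. For $z\in X(\Omega)\setminus\{0\}$, convexity gives $R\le R(z)$ on the segment from $z$ to $Tz$, and $R(Tz)<R(z)$ unless $z$ is a critical point. By Rellich's theorem we obtain:

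**(T)** If $\Omega_k\to\Omega$, the $z_k\in X(\Omega_k)$ are normalized, and $R(z_k)$ and $R(Tz_k)$ have the same finite limit, then along a subsequence $z_k$ and $Tz_k$ converge strongly to the same eigenfunction of $\Omega$.

### Wells

For sign-changing $z$ put
$$E(z)=\max\{R(z^+),R(z^-)\},\qquad \hat z=\frac{z^+}{\|z^+\|_p}-\frac{z^-}{\|z^-\|_p}.$$
Let $P(\Omega)$ be the set of all such $\hat z$ with $z\in X(\Omega)$, with the $L^p$ distance. Paths are always continuous in $W^{1,p}$. The *segment* of $z$ is $\tau\mapsto(1-\tau)z^+-\tau z^-$, $0\le\tau\le1$. On it $R\le E(z)$.

**Lemma 1.** *Let $z:[0,1]^2\to X(\Omega)\setminus\{0\}$ and $e:[0,1]^2\to\mathbb R$ be continuous, with $z(s,0)\ge0\ge z(s,1)$ and $R(z)<e$. Then along some path from $\{s=0\}$ to $\{s=1\}$, the function $z$ changes sign and $E(z)<e$.*

*Proof.* The function $F_e(z^+)-F_e(z^-)$ is negative on the bottom side and positive on the top side. Its zero set therefore contains a continuum joining the other two sides. There $F_e(z^\pm)=F_e(z)/2<0$. Take a path near this continuum. ∎

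An open set $\mathcal W\subset P(U)$ is a *well* for $\Omega$ if its *bottom* $\inf_{\mathcal W\cap X(\Omega)}E$ is less than its *barrier* $\inf_{\partial\mathcal W\cap X(\Omega)}E$.

**Lemma 2.** *A well remains a well for nearby domains, with continuous bottom and lower semicontinuous barrier. The bottom is an eigenvalue, and each minimizer is $\hat u$ for a corresponding eigenfunction $u$.*

*Proof.* Mosco convergence and Rellich's theorem give the first assertion and the existence of a minimizer $z$. Suppose its segment contains no critical point at level $E(z)$. Then $T$ moves the whole segment below that level. Lemma 1, applied to this homotopy, gives a path from $z$ to $\{E<E(z)\}$ that stays below the barrier, which is impossible. The critical point changes sign because $E(z)>\lambda_1$. ∎

In particular $\lambda_2(\Omega)=\min_{P(\Omega)}E$, and $\lambda_2$ is continuous in $\Omega$.

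### What must be constructed

A constant $\Lambda$ is fixed in Section 6. Call an open set of domains a *$\delta$-set* if, for some $c>0$, each member has two eigenvalues below $\Lambda$ whose difference lies in $[c,\delta]$. We shall prove:

**(★)** There are $\delta_m$-sets $\mathcal N_m$, with $\delta_m\to0$ and $\overline{\mathcal N_{m+1}}\subset\mathcal N_m$, and an increasing sequence of smooth domains $G_m\in\mathcal N_m$. If $p>2$, the smaller of the two eigenvalues is always $\lambda_2$.

This implies all three theorems. The domain $\bigcup G_m$ lies in every $\mathcal N_m$, which gives Theorems A and B. The number of eigenvalues of $G_m^\sharp$ below $\Lambda$ tends to infinity, while $\lambda_k(G_m^\sharp)\ge\lambda_k(U^\sharp)\to\infty$. This gives Theorem C.

## 3. Cuts and the second variation

A pair $(\Omega,u)$ is *good* if $\Omega$ is a domain and $u$ is an eigenfunction with exactly two nodal domains. Write $\lambda=R(u)$, $Z=\Omega\cap\{u=0\}$ and $g=|\nabla u|$.

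**Lemma 3.** *For a good pair, $g>0$ on $Z$. Every eigenpair sufficiently close to a good pair is good.*

*Proof.* At an isolated critical point of negative index, at least four level arcs meet, with alternating signs between them [AM]. By the Jordan curve theorem, such a point on $Z$ forces three nodal domains.

Suppose $(\Omega_k,u_k)\to(\Omega,u)$ and $u_k$ has two nodal domains of the same sign, say positive. Along a subsequence, the restrictions of $u_k$ to them converge weakly to $u^1,u^2$, with $u^l(u^+-u^l)=0$ and $u^1u^2=0$. Since $\{u>0\}$ is connected, $u^l\in\{0,u^+\}$. The normalized restrictions have nonzero limits in $X(\Omega)$. Almost everywhere that such a limit is positive, $u^l=u\ne0$. Hence $u^1=u^2=u^+$, a contradiction. ∎

Thus $Z$ is a $C^2$ one-dimensional manifold. Since eigenfunctions are $C^1$, the only critical points on the segment of $u$ are multiples of $u$.

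A *cut* of a good pair is a domain $\{u\ne0\}\cup I$, where $I\ne\emptyset$ is a finite union of open arcs whose closures are disjoint compact arcs in $Z$. These arcs are its *windows*. The function $u$ is an eigenfunction on every cut. If $Z$ contains a closed curve, that curve separates the two nodal domains. Otherwise the cuts exhaust $\Omega$.

Put $\nu=\nabla u/g$, $A=g^{p-2}(\mathrm{Id}+(p-2)\nu\otimes\nu)$, and
$$a(v)=\int A\nabla v\cdot\nabla v,\qquad b(v)=(p-1)\int|u|^{p-2}v^2,\qquad Q=a-\lambda b .$$

For $p>2$ we consider $Q$ only on open sets $O$ of full measure in $U$, and $V(O)$ is the completion of $C_c^\infty(O)$ for $a+b$. It contains $X(O)$ and embeds in $H^1_{\rm loc}(O\cap\{g>0\})$.

For $p<2$ we consider $Q$ only on cuts and on $\{u\neq0\}$, and $V(O)=\{v\in X(O):a(v)<\infty\}$.

For scalars or vectors let
$$\beta(\xi,\eta)=|\xi+\eta|^p-|\xi|^p-p|\xi|^{p-2}\xi\cdot\eta,\qquad \Psi(\xi,\eta)=(|\xi|+|\eta|)^{p-2}|\eta|^2 .$$
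Then $\beta\asymp\Psi$, and the equation for $u$ gives
$$F_\lambda(u+v)=\int\beta(\nabla u,\nabla v)-\lambda\int\beta(u,v).\tag{1}$$

Good pairs $(\Omega_k,u_k)$ with $u_k\to u$ are *admissible* for a good pair $(O,u)$ in the following cases.

* **$p<2$.** The sets $\Omega_k$ and $O$ are cuts of good pairs $(\Omega_k',u_k)\to(\Omega',u)$. The windows of $\Omega_k$ converge to the windows $I$ of $O$, and all $\Omega'_k$ contain a fixed neighborhood of $\overline I$.
* **$p>2$.** We have $\Omega_k\to\Omega\subset O$, all these sets have full measure, and:

  **(H)** weak $H^1$ limits of functions $y_k\in H^1_0(\Omega_k)$ lie in $H^1_0(O)$.

Constant sequences are admissible. Condition (H) holds if $\Omega_k\subset O$. It also passes to cuts, provided their windows accumulate only on the closed windows $\overline I$ of the limiting cut. Indeed, away from $\overline I$ the functions $y_k\operatorname{sign}u_k$ are bounded in $H^1$. So both $y$ and $y\operatorname{sign}u$ are locally $H^1$ there, and $y$ has zero trace on $Z\setminus\overline I$.

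**Proposition 4.** *For an admissible sequence, let $0\ne v_k\in X(\Omega_k)$ tend to $0$ in $W^{1,p}$, and put*
$$t_k^2=\int\Psi(\nabla u_k,\nabla v_k)+\Psi(u_k,v_k).$$
*Along a subsequence, $w_k=v_k/t_k$ converges in $L^1_{\rm loc}(\{gu\neq0\})$ to some $v\in V(O)$, and*
$$\liminf t_k^{-2}\!\int\beta(\nabla u_k,\nabla v_k)\ge\tfrac p2a(v),\qquad t_k^{-2}\!\int\beta(u_k,v_k)\to\tfrac p2b(v).$$

## 4. Proof of Proposition 4

For $\xi\neq0$, the convex functions $\eta\mapsto s^{-2}\beta(\xi,s\eta)$ converge locally uniformly, with their derivatives, as $s\to0$. Once $w_k$ converges weakly, the lower bound therefore follows from Egorov's theorem and convexity. The second limit follows from Vitali's theorem. So we must prove weak compactness, uniform integrability of $\Psi(u_k,v_k)/t_k^2$, and $v\in V(O)$.

### The case $p<2$

We first show that
$$\int\big|\nabla\Psi(u,v)^{1/p}\big|^p\le C\int\Psi(\nabla u,\nabla v),\qquad v\in X(\{u\ne0\}).\tag{2}$$
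It suffices to take $v\in C_c^\infty$. Let $\phi=\Psi(1,\cdot)$, $r=|v/u|$ and $s=|\nabla v|/g$. Then $p\phi(r)\le r\phi'(r)\le2\phi(r)$, so $s\phi'(r)\le\eta\phi(r)+C_\eta\phi(s)$. Testing the equation with $u\phi(r)$ gives
$$(p-1)\int g^p\phi(r)\le\int g^ps\,\phi'(r),\qquad\text{hence}\qquad\int g^p\phi(r)\le C\int g^p\phi(s).$$
The integrand on the left of (2) is at most $Cg^p\phi(r)(1+s/r)^p\le Cg^p(\phi(r)+\phi(s))$. This proves (2).

By Hölder's inequality, $w_k$ is bounded in $W^{1,p}$. Its weak limit $v$ lies in $X(\Omega')$. It has zero trace on $Z\setminus\overline I$, by the argument with $\operatorname{sign}u_k$ above. Hence $v\in X(O)$, and the lower bound gives $a(v)<\infty$.

Cover $\overline I$ by small discs on which $g_k\asymp1$. There $|u_k|^{p-2}$ is bounded in some $L^\gamma$ with $\gamma>1$. Split $\nabla v_k$ according to whether $|\nabla v_k|\le1$. The Riesz potential form of Poincaré's inequality gives
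$$|w_k|\le f_k+t_k^{2/p-1}h_k,$$
with $f_k$ bounded in every $L^r$, $r<\infty$, and $h_k$ bounded in $L^{2p/(2-p)}$. Consequently
$$\Psi(c,v_k)/t_k^2\le C(|c|^{p-2}f_k^2+h_k^p).$$
Taking $c=u_k$ gives uniform integrability on the discs.

Let $\zeta$ be a cutoff supported in the discs and equal to $1$ near $\overline I$. Taking $c=g_k$ controls the term $v_k\nabla\zeta$, so (2) shows that $\Psi(u_k,(1-\zeta)v_k)^{1/p}/t_k^{2/p}$ is bounded in $X(\Omega_k')$. This gives uniform integrability elsewhere, and convergence to zero outside $\Omega'$.

### The case $p>2$

**A uniform inequality.** Write $\rho=g^{p-2}$, $q=g/|u|$, and
$$\|v\|^2=\int\rho|\nabla v|^2,\qquad B(v)=\int(\rho+|u|^{p-2})v^2 .$$
Where $g>0$, write locally $\nu=(\cos\vartheta,\sin\vartheta)$. The equation and $\operatorname{curl}\nabla u=0$ give
$$Y:=(-\partial_2\vartheta,\partial_1\vartheta)=\rho^{-1}A\nabla\log g+\big(\lambda|u|^{p-2}u\,g^{1-p}+\nu\cdot\nabla\log\omega\big)\nu .$$
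Thus $\operatorname{div}Y=0$. For $p$-harmonic functions this identity is classical.

For $\delta\le1$, let $\kappa_\delta$ be a fixed smooth nondecreasing function of $q/\delta$, equal to $0$ for $q\le\delta/2$ and to $1$ for $q\ge\delta$. Since $\nabla\log q=\nabla\log g-\nabla u/u$, completing the square gives $Y\cdot\nabla\kappa_\delta\ge-C_\delta 1_{\{q\ge\delta/2\}}$.

For $v\in C_c^\infty(\Omega)$, test $\operatorname{div}Y=0$ with $(\rho-\eta)^+\kappa_\delta v^2$, apply Young's inequality, and let $\eta\to0$. With $C$ independent of $\delta$, we get
$$\int_{q\ge\delta}\rho v^2|\nabla\log g|^2\le C\|v\|^2+C_\delta\int_{q\ge\delta/2}\rho v^2.\tag{3}$$
Using (3) with $\delta/2$,
$$\|(1-\kappa_\delta)v\|^2+\int|\nabla(\kappa_\delta\rho^{1/2}v)|^2\le C\|v\|^2+C_\delta\int_{q\ge\delta/4}\rho v^2.\tag{4}$$

Next, in the spirit of [Ta], test the equation with $\varphi^2/u$, where $\varphi=(1-\kappa_\delta)v$. Since $q\le\delta$ on the support of $\varphi$,
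$$\lambda\int|u|^{p-2}\varphi^2\le2\delta^{p/2}\Big(\int|u|^{p-2}\varphi^2\Big)^{1/2}\|\varphi\|.$$
Together with (4), this yields $B(v)\le C\delta^p\|v\|^2+C_\delta\int y^2$, where $y=\kappa_{\delta/4}\rho^{1/2}v$. Sobolev's inequality and (4) give
$$\int_{U\setminus K}y^2\le C_\delta|U\setminus K|^{1/2}\big(\|v\|^2+B(v)\big).$$
Hence, for each $\eta>0$, if $|U\setminus K|$ is small enough,
$$B(v)\le\eta\|v\|^2+C_\eta\int_K\rho v^2.\tag{5}$$
These estimates extend to $X(\Omega)$ and hold uniformly for the pairs $(\Omega_k,u_k)$.

**Uniform integrability.** Take $K\Subset\{gu\ne0\}$. By (5), $\|w_k\|_k$ and $B_k(w_k)$ are bounded. So a subsequence converges to some $v$, weakly in $H^1_{\rm loc}(\{gu\neq0\})$ and almost everywhere.

Applying (5) to $(|w_k|-M)^+$ with $M$ large shows that $|u_k|^{p-2}w_k^2$ is uniformly integrable. Also $v_k/t_k^{2/p}$ is bounded in $W_0^{1,p}(U)\subset L^\infty$. Thus $\Psi(u_k,v_k)/t_k^2$ is uniformly integrable.

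**The limit lies in $V(O)$.** An almost everywhere limit of a bounded sequence in $V(O)$ belongs to $V(O)$. We apply this separately to $\kappa_1v$ and $(1-\kappa_1)v$.

By (4) and (H), $y=\kappa_1\rho^{1/2}v$ lies in $H^1_0(O)$. By (3) and Fatou's lemma, $y\nabla\log g\in L^2$. Approximate $y$ in $H^1$ by functions $y_m$ with compact support in $O$ and $|y_m|\le|y|$. By Lemma 3, $g$ is bounded below on each support. So $\rho^{-1/2}y_m$ is bounded in $V(O)$, and $\kappa_1v\in V(O)$.

Let $\theta$ be a cutoff equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\varphi_k=(1-\kappa_{1,k})\theta(|u_k|/s)w_k$. Since $q_k\le1$ on its support, (4) bounds $\|\varphi_k\|_k$ independently of $k$ and $s$. For fixed $s$ and large $k$, the supports lie in one compact subset of $\{u\ne0\}$. We claim that near this set, for small $r$ and $k\ge k(r)$,
$$\rho(x)\,r^{-2}\int_{B_r(x)}\rho_k^{-1}\le C_s.\tag{6}$$

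By [ATU], $g\in C^{1/(p-1)}$ there. If $g(x)\ge C_0r^{1/(p-1)}$ with $C_0$ large, then $g_k\ge g(x)/2$ on $B_r(x)$, and (6) follows.

Otherwise $g_k\le Cr^{1/(p-1)}$ on $B_{2r}(x)$. As $|u_k|$ is bounded below, the equation gives $\rho_k|D^2u_k|\ge c$ almost everywhere. Therefore, as in [DS],
$$\int_{B_r}\rho_k^{-1}\le C\int_{B_r}\rho_k|D^2u_k|^2\le C\int_{B_{2r}}(r^{-2}g_k^p+g_k)\le Cr^{p/(p-1)},$$
which again gives (6). The middle inequality comes from differentiating the equation in $x_l$, testing with $\zeta^2\operatorname{sign}(\partial_lu_k)(|\partial_lu_k|-\eta)^+$ for a cutoff $\zeta$, and letting $\eta\to0$.

By (6) and the Cauchy–Schwarz inequality, the mollifications of $\varphi_k$ at scale $r$ are bounded in $V(O)$. Letting $k\to\infty$ and then $r\to0$ gives $(1-\kappa_1)\theta(|u|/s)v\in V(O)$. By lower semicontinuity, its norm is bounded independently of $s$. Letting $s\to0$ finishes the proof. ∎

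The last estimate also shows that $\rho^{-1}\in L^1_{\rm loc}(\{u\ne0\})$. Hence elements of $V(O)$ are in $W^{1,1}_{\rm loc}(\{u\ne0\})$.

## 5. Local structure near an eigenfunction

Apply Proposition 4 to constant sequences and very small multiples of given functions. It shows that $b$ is a compact form on the Hilbert space $V(O)$. By dominated convergence,
$$F_\lambda(u+sv)=\tfrac p2s^2Q(v)+o(s^2),\tag{7}$$
uniformly on bounded finite-dimensional subsets of $V(O)\cap X(O)$.

Let $i(O)$ be the Morse index of $Q$, and let $j(O)=i(O)+\dim\ker Q$. Both are finite, and $u\in\ker Q$. If $\varphi\ge0$ is a small bump at a point of $Z\cap O$, then
$$Q(|u|)=0,\qquad Q(|u|,\varphi)=-2(p-1)\int_Zg^{p-1}\varphi<0.$$
So $Q(|u|+\alpha\varphi)<0$ for small $\alpha>0$, and $i\ge1$. We call $(O,u)$:

* *stable* if $j=2$;
* *unstable* if $i\ge2$;
* *nondegenerate* if $\ker Q=\mathbb Ru$.

Stable pairs are nondegenerate. We record three facts.

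**(V1)** Near the closed windows of a cut, the norm of $V$ is the $H^1$ norm. So removing window arcs amounts to imposing zero trace on them. By logarithmic cutoffs, removing finitely many sufficiently short arcs preserves $i$.

**(V2)** If all weak limits from subspaces $V_m\subset V(O)$ lie in a closed subspace $V'$, then $j(V_m)\le j(V')$ for large $m$. This follows from compactness of $b$.

**(V3)** On $V(\{u\neq0\})$ we have $Q(v)\ge\int u^2A\nabla(v/u)\cdot\nabla(v/u)$. To see this, test with $v^2/(|u|+\eta)$ on each nodal domain for bounded $v\in X$, and use Fatou's lemma. Thus $Q\ge0$ there, with null space $\operatorname{span}(u^+,u^-)$. By (V2), a cut with one sufficiently short window is stable.

By spectral theory and density, there is a family $\ell$ of $j(O)$ functionals, represented by functions in $C_c^\infty(\{gu\ne0\})$, such that $Q$ is positive definite on $\ker\ell$.

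**Proposition 5.** *Let $(\Omega_k,u_k)$ be admissible for $(O,u)$.*

*(a) There is $c>0$ such that, for large $k$ and all $v\in X(\Omega_k)\cap\ker\ell$ with $\|\nabla v\|_p\le c$,*
$$F_{\lambda_k}(u_k+v)\ge c\int\Psi(\nabla u_k,\nabla v)+\Psi(u_k,v).$$
*In particular, $j(\Omega_k,u_k)\le j(O,u)$.*

*(b) Suppose $(O,u)$ is nondegenerate, and either the sequence is constant, or $p>2$ and $\Omega_k\to O$. If $u_k'\to u$ are eigenfunctions of $\Omega_k$, then $u_k'=u_k$ for large $k$.*

*(c) If $(O,u)$ is stable, then $\hat u$ is a strict local minimizer of $E$ on $P(O)$. So small balls about $\hat u$ are wells.*

*Proof.* (a) A sequence violating the inequality gives, by (1) and Proposition 4, a limit $v\in\ker\ell$ with $Q(v)\le0$. So $v=0$. Both integrals in (1) are then $o(t_k^2)$, contradicting the definition of $t_k$.

(b) Suppose not. Rescale $u_k'$ so that $v_k=u_k'-u_k$ is annihilated by a fixed functional $\ell_0$ of the above kind with $\ell_0(u)\ne0$. By (1), the two eigenvalues differ by $O(t_k^2)$. Subtract the equations. Testing with $v_k$ shows that $\int\Psi(u_k,v_k)\ge ct_k^2$, so the limit $v$ is nonzero.

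The difference of the fluxes is $A_k\nabla v_k$, where $A_k\asymp(g_k+|\nabla v_k|)^{p-2}$, and $A_k^{1/2}\nabla w_k\rightharpoonup A^{1/2}\nabla v$ in $L^2$. Moreover $A_k^{1/2}\nabla\varphi\to A^{1/2}\nabla\varphi$ in $L^2$. For $p>2$ this holds for $\varphi\in C_c^\infty(O)$. For $p<2$ it holds for all $\varphi\in V(O)$, by dominated convergence. The zero-order term is treated in the same way. Thus $v\in\ker Q=\mathbb Ru$, contradicting $\ell_0(v)=0$.

(c) Let $z_m\to\hat u$ in $P(O)$ with $E(z_m)\le\lambda$. By uniform convexity the convergence is strong. The map $\ell$ is invertible on $\operatorname{span}(u^+,u^-)$, so suitable combinations $\alpha_mz_m^+-\alpha_m'z_m^-$ lie in $u+\ker\ell$ and tend to $u$. They satisfy $F_\lambda\le0$, so by (a) they eventually equal $u$. ∎

**Lemma 6.** *If no cut of a good pair is unstable, then every cut is stable.*

*Proof.* Let $D$ be a cut with $j(D)\ge3$. Extend its windows slightly to obtain a cut $O$. Then $i(O)=1$. Fix $e\in V(O)$ with $Q(e)<0$. Every $v$ with $Q(v,e)=0$ and $Q(v)\le0$ belongs to $\ker Q$. Hence the kernel on $V(O)$ contains some $v\in V(D)\setminus\mathbb Ru$.

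Near a window $\Gamma$ of $O$, kernel elements solve a uniformly elliptic equation with $C^1$ leading coefficients and potential $O(\operatorname{dist}(x,Z)^{p-2})$. They are therefore $C^1$. They also satisfy unique continuation, since the potential is in some $L^\gamma$ with $\gamma>1$ [Al].

Our $v$ vanishes on a subarc of $\Gamma$. We claim that $\partial_\nu v/\partial_\nu u$ is constant there. The argument adapts the nodal arguments of Courant and Cheng.

If the ratio is not constant, subtract a multiple of $u$ so that it has opposite signs at two points. We obtain four half-discs, with alternating signs of $v$, around the arc joining these points. Approximate $v$ by compactly supported Lipschitz functions $v_m$ equal to $v$ near this arc. The approximation is in $V(O)$ if $p>2$ and in $X(O)$ if $p<2$.

By the Jordan curve theorem, after passing to a subsequence and possibly changing sign, the two positive half-discs lie in different components of $\{v_m>0\}$. The restrictions of $v_m$ to these components have weak limits $\varphi_l=v1_{S_l}\in V(O)$, with $S_1,S_2$ disjoint. Then $Q(\varphi_l)=Q(v,\varphi_l)=0$ and $Q(\varphi_1,\varphi_2)=0$.

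A nontrivial combination of $\varphi_1,\varphi_2$ is $Q$-orthogonal to $e$, and so lies in the kernel. It vanishes on the negative half-discs but not on both positive ones. This contradicts unique continuation and proves the claim.

Thus some $v-cu$ has zero Cauchy data on the subarc, and $v=0$ on all of $\Gamma$. This holds for every window, so (V3) gives $v\in\operatorname{span}(u^+,u^-)$. Since $v$ is $C^1$ across $\Gamma$, we get $v\in\mathbb Ru$, a contradiction. ∎

Call a sign-changing eigenfunction $u$ *escaping* if, for every $\delta>0$, some path in $P(\Omega)$ leads from $\hat u$ to $\{E<\lambda\}$ within $\{E<\lambda+\delta\}$. If $\hat u$ is not a local minimizer, then $u$ is escaping, because lower points converging to $\hat u$ converge strongly.

**Lemma 7.** *An unstable eigenfunction is escaping.*

*Proof.* Consider the path $u+\tau|u|$, $-1\le\tau\le1$. With $\varphi$ the bump above and $s>0$ small, the derivative of $F_\lambda$ at $u\pm s|u|$ in the direction $\pm\varphi$ is at most $-cs$. So for some $\alpha_0>0$,
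$$F_\lambda\big(u\pm s(|u|+\alpha\varphi)\big)\le s^2(-c\alpha+C\alpha^2)<0,\qquad0<\alpha\le\alpha_0 .$$
Since $i\ge2$, the vectors $\pm(|u|+\alpha_0\varphi)$ can be joined within $\{Q<0\}$ in a finite-dimensional subspace of $V\cap X$. By (7), we can replace the part $|\tau|\le s$ by a detour of size $O(s)$ whose interior lies in $\{R<\lambda\}$.

The new path contains no critical point at level $\lambda$, so $T$ moves it strictly below $\lambda$. Apply Lemma 1 to the combined homotopy, on which $R\le\lambda+o(1)$ as $s\to0$. ∎

**Lemma 8.** *Let $p>2$, let $(\Omega,u)$ be nondegenerate and unstable, and let $\Omega_k\to\Omega$ have full measure. Then for large $k$ there are unstable eigenfunctions $u_k\to u$ of $\Omega_k$.*

*Proof.* Choose a maximal negative subspace $N\subset C_c^\infty(\Omega)$. It stays negative for nearby eigenpairs, so only existence is at issue.

Let $\pi$ be the projection onto $N$ along $\mathbb Ru\oplus\ker\ell$. We work on the unit sphere of $L^p$. By Proposition 5(a) and uniform convexity, $R\ge\lambda$ on $X(\Omega)\cap\ker\pi$ within a closed ball $\mathcal B$ about $u$. Hence $R\ge\lambda-o(1)$ on $X(\Omega_k)\cap\ker\pi\cap\mathcal B$.

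Fix a small $r$ such that $u$ is the only eigenfunction of $\Omega$ within distance $r$ of $u$. Suppose, along a subsequence, that $\Omega_k$ has none. Let $\Phi(z)$ be the normalization of $(1-\theta)z+\theta Tz$, where the cutoff $\theta$ is $1$ for $\|z-u\|_p\le r$ and $0$ for $\|z-u\|_p\ge2r$. For small $r$, the iterates and connecting homotopies starting within distance $r$ stay in $\mathcal B$.

Take a small disc about $u$ in $u+N$, approximate it in $X(\Omega_k)$, and normalize. By (7), $R\le\lambda+o(1)$ on the disc and $R\le\lambda-c$ on its boundary.

By (T), every orbit starting in the disc leaves the $r$-ball. When it does, $R\le\lambda-c'$ with $c'>0$ independent of $k$. Otherwise (T) would give an eigenfunction of $\Omega$ at distance $r$ from $u$. By compactness, some iterate maps the whole disc into $\{R<\lambda-c'/2\}$.

The boundary avoids $\ker\pi$ throughout this homotopy. By degree theory the final disc meets $\ker\pi$, a contradiction. ∎

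**Lemma 9.** *Let $p<2$ and let $(\Omega,u)$ be good and escaping. Let $D_k\to\Omega$ be cuts on which $u$ is stable, and let $\delta>0$. For large $k$, every domain near $D_k$ has eigenvalues $m<d$ within $\delta$ of $\lambda$, with $d-m\ge c_k>0$.*

*If $u$ is an isolated eigenfunction of $\Omega$, then these domains also have an escaping eigenfunction within $\delta$ of $u$.*

*Proof.* Let $\mathcal W$ be a small ball about $\hat u$ that is a well for $D_k$. For $\Omega'$ near $D_k$, let $z_0$ be a minimizer in $\mathcal W$ and put $m=E(z_0)$. Let $d$ be the infimum of $\max E$ over paths from $z_0$ to $\{E<m\}$. Then $d$ is at least the barrier.

As $\Omega'\to D_k$, we have $z_0\to\hat u$ strongly. Approximating the escaping paths of $\Omega$ therefore shows that $m$ and $d$ are arbitrarily close to $\lambda$ when $k$ is large and $\Omega'$ is close to $D_k$.

Take a competing path with $E<d+\eta$. Apply $T$ to all its segments, and prepend the homotopy from the segment of $z_0$ to its image. For small $\eta$, Lemma 1 gives a competing path on which $E<R+\eta$. By (T), each of its points either has $R<d-\eta$, and hence $E<d$, or lies near the compact set $K$ of eigenfunctions at level $d$. The distance to $K$ tends to zero with $\eta$.

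If no element of $K$ is escaping, then $E\ge d$ near $K$. The two alternatives then split the path into disjoint open sets, so the path stays in $\{E<d\}$. This contradicts the definition of $d$.

If $u$ is isolated, fix $r$ so that no other eigenfunction $z$ of $\Omega$ at level $\lambda$ has $\|\hat z-\hat u\|_p\le r$. Take $\mathcal W$ of smaller radius. If the new path reaches distance $r$ from $\hat u$, then $E<m$ at that point, for $k$ large, $\Omega'$ near $D_k$ and $\eta$ small. Otherwise (T) would produce an excluded eigenfunction of $\Omega$.

Stop the path there. The preceding argument now gives an escaping $z\in K$ with $\|\hat z-\hat u\|_p\le r$. Such eigenfunctions tend to $u$. ∎

## 6. The initial configuration

**Lemma 10.** *For some $\varepsilon>0$, there is a good pair with eigenfunction $u_0$ and cuts $D_0\subset O_0$ such that $D_0$ is stable and $O_0$ is unstable. If $p>2$, we can also arrange that $j(O_0)=3$ and that $\pm u_0$ are the only second eigenfunctions of $D_0$.*

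*Proof.* Let
$$U_\eta=U\setminus\{(0,x_2):\ \big||x_2|-\tfrac12\big|\ge\eta\}.$$
This consists of two rectangles joined through two small gaps. Let $u_\eta$ be the odd extension in $x_2$ of the first eigenfunction of the upper half. The pair $(U_\eta,u_\eta)$ is good.

For $\varepsilon=0$, $u_\eta$ is even in $x_1$. As $\eta\to0$, it converges strongly to a function $u$ with two nodal domains in each rectangle. By simplicity of the first eigenvalue, the same holds with sufficiently small $\varepsilon=\varepsilon(\eta)>0$. By (V3), choose in each rectangle one window giving a stable cut. Let $O_\eta$ be the cut of $U_\eta$ with these two windows.

Fix $s>0$. For small $\eta$ we have $|u_\eta|<s$ near the gaps. This follows from uniform convergence on small circles around the gaps and comparison inside them. With $\varphi$ a bump at the left window, the function
$$v=(|u_\eta|-s)^+1_{\{x_1<0\}}+\alpha\varphi$$
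therefore lies in $V(O_\eta)$. As $\eta\to0$ and then $s\to0$, $Q(v)$ tends to $Q(|u|1_{\{x_1<0\}}+\alpha\varphi)$, which is negative for small $\alpha$. The same construction on the right has disjoint support. Hence $O_\eta$ is unstable for small $\eta$.

Let $p>2$. Functions even and odd in $x_2$ are $Q$-orthogonal. By (V3), the odd ones contribute $1$ to $j(O_\eta)$. In the limit, the even ones contribute $1$ for each rectangle. The proofs of Propositions 4 and 5(a) apply unchanged to even functions, to weights tending to $1$, and to this two-component limit. Condition (H) holds because points have zero $2$-capacity. Thus the even functions contribute at most $2$, and $j(O_\eta)=3$.

Fix such an $\eta$, and call the resulting cut and eigenfunction $O_0$ and $u_0$. Let $D_0\subset O_0$ have one short window, so that it is stable. As this window shrinks to a point, minimizers of $E$ converge to minimizers on $\{u_0\ne0\}$. By simplicity on each nodal domain, the latter are $\pm\hat u_0$. By Proposition 5(c) for one fixed stable cut, the minimizers eventually equal $\pm\hat u_0$. ∎

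Fix this $\varepsilon$ and set $\Lambda=R(u_0)+1$.

## 7. Proof of (★) for $p>2$

By Lemma 3 and Proposition 5(a), there is an open neighborhood $\mathcal V$ of $(D_0,u_0)$ in which every eigenpair on a full-measure subdomain of $O_0$ is good and has $j\le3$. Such a pair is nondegenerate if it is unstable. We also require all eigenvalues in $\mathcal V$ to be below $\Lambda$.

A *state* consists of cuts $D\subset O\subset O_0$, of full measure, of a good pair with eigenfunction $u$, such that:

* $(D,u)\in\mathcal V$;
* $D$ is stable and $O$ is unstable;
* $\pm u$ are the only second eigenfunctions of $D$.

**Proposition 11.** *Given a state, a neighborhood $\mathcal N$ of $D$, and $\delta>0$, there is a state $(D',O',u')$ such that $D'\in\mathcal N$ has a well with bottom in $(\lambda_2(D'),\lambda_2(D')+\delta)$.*

This implies (★). By Lemma 2, a small neighborhood of $D'$ is a $\delta$-set. Choose in it a smooth domain $G\Subset D'$ containing the previous one. Then repeat within a neighborhood of $D'$ whose members contain $\overline G$. Lemma 10 starts the induction.

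*Proof.* Choose a small closed $L^p$ ball $\mathcal B$ about $u$ containing no other eigenfunction of $D$. Shrink $\mathcal N$ so that, for its members, second eigenfunctions lie in $\pm\mathcal B$, and all eigenfunctions in $\mathcal B$ are very close to $u$. In particular, the latter lie in the interior of $\mathcal B$, give pairs in $\mathcal V$, and have eigenvalues within $\delta/4$ of $R(u)$.

**Step 1: closing windows continuously.** Using (V1), remove short arcs from $O\setminus D$ so that each window of $O$ contains at most one window of $D$. Enclose the closed windows of $O$ in disjoint thin tubes, each with boundary crossing the nodal line transversally at two slit points. Let $\Sigma$ be the union of the tube boundaries.

Suppose $\Omega_k\subset O$ have full measure, converge to $D$, and agree with $O$ on a fixed neighborhood of $\Sigma$. Let $u_k\in\mathcal B$ be eigenfunctions. By $C^1$ convergence up to the slits, $u_k$ eventually has the sign of $u$ on a fixed smaller neighborhood of $\Sigma$ in $O$. So its nodal set does not cross $\Sigma$.

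The nodal set contains no closed curve. Such a curve would separate the two signs, but both signs occur on each connected tube boundary. Hence the cuts of $(\Omega_k,u_k)$ exhaust $\Omega_k$. They agree with $O$ near $\Sigma$.

Let $C_k\to D$ be any such cuts. Inside their windows choose arcs converging to the windows of $D$. These define cuts $D_k\to D$. Because of the tubes, each window of $C_k$ contains at most one chosen arc. Shrink each window from its ends, to that arc or to nothing.

This gives a continuous decreasing path of cuts from $C_k$ to $D_k$, uniformly close to $D$. By Proposition 5(b), $u_k$ is eventually the only eigenfunction of $D_k$ in $\mathcal B$. We call this a *closing path*.

Thus a closing path exists within any prescribed neighborhood of $D$, whenever the domain and the initial cut are sufficiently close to $D$. We use this twice, starting so close to $D$ that both paths stay in $\mathcal N$.

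**Step 2: replacing a slit by points.** Let $\Omega=O\setminus K$, where $K$ is a finite, sufficiently dense subset of $O\setminus D$. Since $p>2$, $\Omega$ is as close to $D$ as we wish. Since points have zero $2$-capacity, $u$ remains unstable on $\Omega$.

Let $u^1\in\mathcal B$ be a second eigenfunction of $\Omega$. It is not unstable, by Lemma 7. So all its cuts are stable, by Lemma 6. By Lemma 8, a sufficiently large cut $\Omega_0$ of $(\Omega,u^1)$ still has an unstable eigenfunction in $\mathcal B$.

Let $(\Omega_t)_{0\le t\le1}$ be a closing path for $u^1$. The set of $t$ for which $\Omega_t$ has an unstable eigenfunction in $\mathcal B$ is open, by Lemma 8. It contains $0$ but not $1$. Let $t_*$ be the first parameter outside it.

Choose $t_k\uparrow t_*$ and unstable eigenfunctions $u_k\in\mathcal B$ of $\Omega_{t_k}$ converging to some $u_*$. Then $u_*$ is not unstable on $\Omega_{t_*}$. Also $u_*\ne u^1$, since otherwise Proposition 5(b) would give $u_k=u^1$.

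**Step 3: a new stable cut.** Choose a small well $\mathcal W$ about $\hat u^1$ for $\Omega_{t_*}$ whose closure excludes $\pm\hat u_*$. Take a cut of $(\Omega_{t_*},u_*)$ so large that $\mathcal W$ remains a well, with almost the same bottom. This cut is stable by Lemma 6.

For large $k$ put $u'=u_k$, and let $D'_0$ be the cut of $(\Omega_{t_k},u')$ with corresponding nearby windows. It is stable by Proposition 5(a). The set $\mathcal W$ is a well for it and excludes $\pm\hat u'$.

Choose a cut $O'\supset D_0'$ of $(\Omega_{t_k},u')$ large enough to be unstable. Let $(D'_s)_{0\le s\le1}$ be a closing path for $u'$. Each $D'_s$ is stable.

**Step 4: making $u'$ the second eigenfunction.** Put $\lambda'=R(u')$. By Proposition 5(c), small closed balls about $\pm\hat u'$ contain no other point of $P(D'_0)$ with $E\le\lambda'$. Let $S$ be the set of $s$ for which $P(D'_s)$ contains a point other than $\pm\hat u'$ with $E\le\lambda'$. Then $S$ is closed. By Lemma 2 and the property of closing paths, $1\notin S$.

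If $S$ is empty, take $D'=D_0'$ and the well $\mathcal W$.

Otherwise let $s_*=\max S$. By continuity, $\lambda_2(D'_{s_*})=\lambda'$. The complement of the two closed balls is therefore a well for $D'_{s_*}$ with bottom $\lambda'$. For $s$ slightly larger than $s_*$ it remains a well, with bottom in $(\lambda',\lambda'+\delta)$. Take $D'=D'_s$.

In both cases $\pm u'$ are the only second eigenfunctions of $D'$. ∎

## 8. Proof of (★) for $p<2$

**Lemma 12.** *Let $D\subset O$ be cuts, with $D$ stable and $O$ unstable. Arbitrarily close to $O$, and between $D$ and $O$, there are both stable cuts and nondegenerate unstable cuts.*

*Proof.* Let $\Gamma$ be the part of the windows of $O$ outside the closed windows of $D$. From each arc of $\Gamma$ remove $N$ equally spaced arcs of length $N^{-\gamma}$, where $\gamma(2-p)>1$. Their total $p$-capacity is $O(N^{1-\gamma(2-p)})$, so the resulting cuts converge to $O$.

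For $v$ vanishing on the removed arcs, the trace and logarithmic capacity inequalities on discs of radius $C/N$ give
$$\int_\Gamma v^2\le C\,\frac{\log N}N\,a(v).$$
Weak limits therefore lie in $V(D)$. By (V2), these cuts are eventually stable.

For the second assertion, a kernel element on $O$ that vanishes on $\Gamma$ lies in $V(D)$, hence in $\mathbb Ru$. Since the kernel is finite-dimensional, vanishing at finitely many suitable points of $\Gamma$ has the same consequence.

Remove short arcs around these points. By (V1), the new space contains a negative subspace of dimension $i(O)$. Any new kernel element is null for $Q$ and $Q$-orthogonal to this subspace. It therefore belongs to the old kernel, and hence to $\mathbb Ru$. ∎

A *state* now consists of a stable cut $D$ and an unstable cut $O\supset D$ for an eigenfunction $u$ with $R(u)<\Lambda$, a smooth domain $G\Subset D$, and an open neighborhood $\mathcal N$ of $O$. Lemma 10 provides a state.

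**Proposition 13.** *Given a state and $\delta>0$, either (★) holds, or there is a state $(D',O',u',G',\mathcal N')$ such that $G\subset G'\in\mathcal N$, $\overline{\mathcal N'}\subset\mathcal N$, and $\mathcal N'$ is a $\delta$-set.*

Iterating with $\delta\to0$ proves (★) in either case.

*Proof.* By Lemma 12 we may assume that $O$ is nondegenerate. By Proposition 5(b), $u$ is then the only eigenfunction of $O$ in a closed $L^p$ ball $\mathcal B$. It is escaping by Lemma 7.

By Lemma 12, choose a stable cut $\widetilde D\in\mathcal N$ with $D\subset\widetilde D\subset O$. Choose a smooth domain $G'\in\mathcal N$ meeting $Z$, with $G\subset G'\Subset\widetilde D$, and a compact neighborhood $C\subset\widetilde D$ of $\overline{G'}$. Applying Lemma 12 again, take stable cuts $D_k\to O$ with $\widetilde D\subset D_k\subset O$.

For large $k$, the domain $D_k$ has a neighborhood $\mathcal N'$, with $\overline{\mathcal N'}\subset\mathcal N$, such that:

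1. $\mathcal N'$ is a $\delta$-set.
2. Each $\Omega\in\mathcal N'$ has a good escaping eigenfunction $u'\in\mathcal B$ with eigenvalue below $\Lambda$.
3. If moreover $C\subset\Omega$, then $(\Omega,u')$ has a stable cut containing $\overline{G'}$.

The first two properties follow from Lemmas 9 and 3. For the third, apply Proposition 5(a) with windows that cover $Z\cap\overline{G'}$ and lie compactly in the interior of $C$. The limiting cut is contained in $\widetilde D$, so it is stable.

We also need to exclude closed nodal curves. Fix an interior point $x_0$ of a slit of $O$ along the nodal line of $u$. Say that $\Omega$ has property $(*)$ if it agrees with $O$ near $x_0$, and each of its eigenfunctions in $\mathcal B$ has nonzero one-sided normal derivatives at $x_0$, with the same signs as those of $u$.

By compactness and boundary regularity, $(*)$ persists under small perturbations that leave a fixed neighborhood of $x_0$ unchanged. So $D_k$ has $(*)$ for large $k$. Under $(*)$, both nodal domains of $u'$ accumulate at $x_0$, and $u'\ne0$ in $\Omega$ near $x_0$. Thus $u'$ has no closed nodal curve. Its cuts exhaust $\Omega$ and agree with $\Omega$ near $x_0$.

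Now start with $\Omega_1=D_k$ and $\mathcal N_1=\mathcal N'$. Suppose $\Omega_m\in\mathcal N_m\subset\mathcal N'$ contains $C$ and has $(*)$. Take $u'$ from property 2. There are two cases.

*Some cut of $(\Omega_m,u')$ is unstable.* Enlarge it to a cut $O'\in\mathcal N'$ containing the stable cut $D'$ from property 3. This is the required new state.

*No cut is unstable.* Then all cuts are stable, by Lemma 6. Choose a smooth domain $G_m\Subset\Omega_m$ in $\mathcal N_m$, containing $G_{m-1}$ if $m>1$. Apply Lemma 9 to cuts exhausting $\Omega_m$. We obtain a cut $\Omega_{m+1}\supset C\cup\overline{G_m}$ with property $(*)$, and a $(1/m)$-set $\mathcal N_{m+1}\ni\Omega_{m+1}$ with $\overline{\mathcal N_{m+1}}\subset\mathcal N_m$.

If the first case never occurs, these sequences establish (★). ∎

This completes the proofs of Theorems A, B and C.
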